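# A characterization of algebraic Anosov diffeomorphisms by their unstable foliation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every known Anosov diffeomorphism of a closed manifold is topologically conjugate to an affine map of an infra-nilmanifold, and it is a long-standing conjecture that there are no others. Outside codimension one, the classical cases of this conjecture restrict the topology of the manifold, the spectrum of the map, or both invariant foliations.

We prove the conjecture under a hypothesis on the unstable foliation alone. If the unstable leaves of a transitive Anosov diffeomorphism are the orbits of a Hölder action of $\mathbb R^k$, then the diffeomorphism is conjugate to an affine map of an infra-nilmanifold. The action need not be compatible with the map. We also show that an Anosov diffeomorphism, transitive or not, is conjugate to such an affine map exactly when, on a finite cover, it normalizes a Hölder action of a nilpotent Lie group along its unstable leaves.

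## 1 Introduction

A diffeomorphism $f$ of a closed connected manifold $M$ is *Anosov* if $TM$ is the sum of two $df$-invariant subbundles $E^s$ and $E^u$, on which the iterates of $df$ respectively decay and grow exponentially. Hyperbolic matrices in $\mathrm{GL}(n,\mathbb Z)$ give examples on tori. Smale [Sm] described an example on a non-toral nilmanifold and asked for a classification. We call $f$ *algebraic* if it is topologically conjugate to an affine Anosov diffeomorphism of an infra-nilmanifold (see [Dek] for this terminology). The central conjecture of the subject is that every Anosov diffeomorphism is algebraic.

The classification problem thus has two halves. One is to decide which infra-nilmanifolds occur. This is a question about rational nilpotent Lie algebras, and Deré and Witdouck [DW] answered it for all nilmanifolds coming from rational forms of Lie algebras associated to graphs. The other half is the conjecture itself, without which such results say nothing about other manifolds. This paper concerns the second half.

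The conjecture is known when $M$ is an infra-nilmanifold [Fr, Ma] and when $E^s$ or $E^u$ is one-dimensional [Fr, Ne]. It is known when the spectrum of $df$ is pinched [BM, Nek], and when both foliations are smooth and $f$ preserves a smooth affine connection [BL]. Hammerlindl [Ha] showed that it is equivalent to a polynomial bound on the way the two lifted foliations intersect, and deduced it when both are quasi-isometric. Recently Zhang [Zh] proved it for holomorphic maps of complex codimension one.

Among these results, the codimension one theorem stands out because it uses a property of just one foliation. We extend it to unstable foliations of any dimension, keeping the fact that a foliation by lines is given by a flow.

Let $G$ be a simply connected nilpotent Lie group with $\dim G=\dim E^u$. An *unstable action* of $G$ is a free right action $M\times G\to M$ whose orbits are the unstable leaves and which is Hölder continuous on compact subsets of $M\times G$. On a finite cover of $M$, the definition refers to the lifted foliation.

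**Theorem A.** *Let $f$ be a transitive $C^1$ Anosov diffeomorphism of $M$ and let $k=\dim E^u$. The following are equivalent.*

1. *Some finite cover of $M$ carries an unstable action of $\mathbb R^k$.*
2. *The map $f$ is algebraic, and the unstable subgroup of its affine model is abelian.*

Condition (1) does not involve the topology of $M$, the rates of $f$, the stable foliation, or the way $f$ moves the action. For $k=1$ it always holds, since one can orient the leaves on a double cover and parametrize them by the Margulis measure. For $k\ge2$ the manifold need not be covered by a torus (Example 5.2).

We say that $f$ *normalizes* an unstable action if $f(xg)=f(x)\alpha(g)$ for some automorphism $\alpha$ of $G$. With this compatibility, neither commutativity nor transitivity is needed.

**Theorem B.** *A $C^1$ Anosov diffeomorphism is algebraic if and only if some iterate has a lift to a finite cover which normalizes an unstable action.*

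Theorem A gives an exact reformulation of the transitive conjecture in codimension two, and hence in dimension at most five.

**Corollary C.** *A transitive Anosov diffeomorphism with $\dim E^u=2$ is algebraic if and only if some finite cover carries an unstable action of $\mathbb R^2$.*

In the smooth category we obtain one-sided counterparts of [BL], with a topological conclusion and no regularity assumption on $E^s$.

**Corollary D.** *Let $f$ be a smooth Anosov diffeomorphism, and let $X_1,\dots,X_k$ be smooth vector fields forming a basis of $E^u$ at every point. Then $f$ is algebraic in each of the following cases:*

1. *$f$ is transitive and the $X_i$ commute;*
2. *each $f_*X_i$ is a linear combination of $X_1,\dots,X_k$ with constant coefficients.*

The full conjecture is not proved here. We also do not know whether transitivity can be dropped from Theorem A, or normalization from Theorem B when $G$ is non-abelian.

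The main difficulty is that a pair of points in an unstable leaf, when slid along a stable path, might separate infinitely far in finite time. Stable holonomy does not preserve the given action, even in algebraic examples. We show that it does preserve a finite tower of additive cocycles, each defined on the kernel of the previous one. Such a tower lets us slide pairs one level at a time, with polynomial bounds.

Several ingredients are borrowed. Passing from the sliding of paths to a global product structure is Brin's strategy [Br], and the last step is the theorem of Hammerlindl [Ha], which rests on Brin–Manning and Gromov. The cocycles in Section 4 are defined by the limit that Franks [Fr] used for his semiconjugacy, and are estimated by the Lyapunov–Perron method. Lemma 2.4 is a quantitative form of the unique ergodicity theorem of Bowen and Marcus [BMa]. Filtrations by growth rate play a similar role for boundary maps of negatively curved homogeneous spaces [Xi].

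Section 2 collects preliminaries. Section 3 reduces both theorems to the construction of a tower. Section 4 proves Theorem A, and Section 5 contains the remaining proofs and an example.

## 2 Preliminaries

Throughout, $C$ denotes a constant that may change from line to line. It never depends on the points or on the number of iterates under consideration.

### 2.1 Holonomy and product structure

We refer to [KH] for the basic theory. The stable and unstable leaves $W^s(x)$ and $W^u(x)$ are homeomorphic to Euclidean spaces. We write $d^s,d^u$ for the distances inside the leaves, $B^u(x,R)$ for closed balls in $W^u(x)$, and $d$ for the distance in $M$. Choose an adapted metric and constants $1<\lambda\le\kappa$ such that $f$ contracts $d^s$ and $f^{-1}$ contracts $d^u$ by the factor $\lambda^{-1}$, while $f^{\pm1}$ are $\kappa$-Lipschitz.

An *unstable pair* is a pair $(x,y)$ with $y\in W^u(x)$, and its *size* is $d^u(x,y)$. Let $\mathcal U_R\subset M\times M$ be the set of unstable pairs of size at most $R$, with the metric induced from $M\times M$.

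A connected subset of a leaf that lies in a foliation chart is contained in a single plaque. We use three standard consequences of this fact and of the local product structure.

- **(H1)** On $\mathcal U_R$ we have $d^u\le C_R\,d$. To see this, iterate backwards until the pair lies in a plaque.
- **(H2)** There is $\varepsilon_0>0$ with the following property. If $c$ and $c'$ are paths in unstable leaves, $c$ has length at most $R$, and $d(c(t),c'(t))\le\varepsilon_0$ for all $t$, then the endpoints of $c'$ form a pair of size at most $C(R+1)$.
- **(H3)** For every $R$ there is $\delta_R>0$ such that, whenever $d^s(x,x')\le\delta_R$, the stable holonomy $h=h_{x,x'}:B^u(x,R)\to W^u(x')$ is defined. It is an embedding with $h(x)=x'$ and $h(y)\in W^s(y)$. It is continuous in $(x,x',y)$ and is the identity if $x'=x$. For some $\theta>0$,
$$d^s(y,h(y))\le\min\{\varepsilon_0,\;C_R\,d^s(x,x')^\theta\}.$$

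Each leaf in the universal cover $\widetilde M$ projects bijectively onto a leaf in $M$, so these notions lift to $\widetilde M$.

**Theorem 2.1** ([Ha, Theorem 1.1]). *An Anosov diffeomorphism is algebraic if and only if there is a polynomial $p$ such that, for all $x,y\in\widetilde M$, the leaves $W^s(x)$ and $W^u(y)$ meet in exactly one point $z$, and $d^s(x,z)+d^u(z,y)<p(d(x,y))$.*

This condition involves only the lifted foliations. Hence $f$ is algebraic as soon as a lift of an iterate to a finite cover is algebraic.

Given a finite connected cover, some iterate of $f$ lifts to it, because $\pi_1(M)$ has finitely many subgroups of each index. If $f$ is transitive, the lift has dense periodic points. It is then topologically mixing, by the spectral decomposition theorem and connectedness.

### 2.2 Unstable actions

Give $G$ a left-invariant Riemannian metric and put $|g|=d(e,g)$. For an unstable action, define $\chi(x,y)\in G$ by $y=x\,\chi(x,y)$. Then $\chi(x,z)=\chi(x,y)\chi(y,z)$.

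**Lemma 2.2.** *Each orbit map $G\to W^u(x)$ is a homeomorphism, and*
$$|\chi(x,y)|\le C(1+d^u(x,y)),\qquad d^u(x,y)\le C(1+|\chi(x,y)|).$$
*Moreover, $\chi$ is Hölder continuous on every $\mathcal U_R$.*

*Proof.* By uniform continuity there is $r>0$ such that $x\cdot\{|g|\le r\}$ lies in a small foliation chart, and hence in the plaque of $x$. So the orbit maps are continuous for the leaf topology. They are homeomorphisms by invariance of domain.

By freeness and compactness, $d(x,xg)\ge c>0$ whenever $|g|=r$. Thus $x\cdot\{|g|<r\}$ contains the open leaf ball of radius $c$. Cutting geodesics into short pieces gives both inequalities.

We claim that $|g|\le C\,d(x,xg)^\theta$ for $g$ in a given compact set. Away from $e$ this follows from compactness. If $g=\exp X$ with $0<\|X\|\le1$, choose an integer $m$ with $1\le m\|X\|\le2$. Then, for a constant $c'>0$,
$$c'\le d(x,xg^m)\le\sum_{i<m}d\big(xg^i,(xg)g^i\big)\le Cm\,d(x,xg)^\theta .$$
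Since $|g|\le\|X\|\le2/m$, the claim follows.

If $(x,xg)$ and $(x',x'g')$ are $\delta$-close in $\mathcal U_R$, then $d(x'g,x'g')\le C\delta^\theta$. The claim, applied at $x'g$, gives $|g^{-1}g'|\le C\delta^{\theta^2}$. ∎

**Lemma 2.3.** *If $f$ is algebraic, then it has a lift to a finite cover which normalizes an unstable action of the unstable subgroup $N^u$ of its affine model.*

*Proof.* The affine model lifts to a nilmanifold $\Lambda\backslash N$ as $\Lambda n\mapsto\Lambda a\,\alpha(n)$. By definition, the Lie algebra of $N^u$ is the sum of the generalized eigenspaces of $d\alpha$ for eigenvalues of modulus greater than one. Right translation by $N^u$ has the unstable leaves as its orbits and is normalized by the map. It is free because the leaves are simply connected.

A conjugacy between Anosov diffeomorphisms preserves unstable leaves and is bi-Hölder [KH, Theorem 19.1.2]. It therefore carries this action to a finite cover of $M$. ∎

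### 2.3 Equidistribution of large cubes

In this subsection $f$ is transitive and $G=\mathbb R^k$. We write $x+v$ for the action and $y-x$ for $\chi(x,y)$.

The unstable leaves carry Radon measures $m^u$, the Margulis measures. They are positive on open sets, invariant under stable holonomy, and multiplied by a constant under $f$ [RS]. By holonomy invariance and compactness, unit balls in the leaves have uniformly bounded mass.

Fix a Markov partition [Bo]. An *$n$-tile* is a set $f^n(T)$, where $T$ is an unstable fibre of a rectangle. For $x$ in a dense subset of $M$ and every $n\geq 0$, the $n$-tiles in $W^u(x)$ partition that leaf up to a null set. Let $m$ be the measure of maximal entropy. For every Hölder function $\phi$ there is $q<1$ such that
$$\frac1{m^u(S)}\int_S\phi\,dm^u=m(\phi)+O(q^n)\qquad\text{for every $n$-tile }S.\tag{1}$$
Indeed, $m^u|_T$ is a Parry measure in the symbolic coding, and $\phi$ is exponentially close to a function of the symbols in positions $|i|\le n/3$. So (1) follows from the Perron–Frobenius theorem for the transition matrix.

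**Lemma 2.4.** *For every Hölder function $g$ on $M$ there are $\bar g\in\mathbb R$ and $\varepsilon>0$ such that, for all $x\in M$ and $R\ge1$,*
$$R^{-k}\int_{[0,R]^k}g(x+v)\,dv=\bar g+O(R^{-\varepsilon}).$$

*Proof.* By continuity it suffices to treat $x$ in the dense set above. Put $Q=[0,R]^k$ and choose $n$ with $\kappa^n\le\sqrt R<\kappa^{n+1}$. The $n$-tiles have diameter $O(\sqrt R)$, so those meeting the boundary of $x+Q$ have total mass $O(R^{k-1/2})$. Summing (1) over the tiles inside $x+Q$ gives, for every Hölder $\phi$ and some $\varepsilon>0$,
$$\int_{x+Q}\phi\,dm^u=m(\phi)\,m^u(x+Q)+O(R^{k-\varepsilon}).\tag{2}$$

To pass to Lebesgue measure, take a nonzero even Lipschitz function $\varphi\ge0$ supported in the unit ball of $\mathbb R^k$, and put
$$\Psi(z)=\int_{W^u(z)}\varphi(y-z)\,dm^u(y)>0 .$$
The function $\Psi$ is Lipschitz along the action. If $z'\in W^s(z)$ is close to $z$, then (H3) and Lemma 2.2 show that $h(y)-z'$ and $y-z$ differ by at most a constant times a fixed power of $d(z,z')$. As $h$ preserves $m^u$, the function $\Psi$ is also Hölder along stable leaves. It is therefore Hölder on $M$, and so is
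$$\tilde g(y)=\int_{\mathbb R^k}\varphi(v)\,\frac{g(y+v)}{\Psi(y+v)}\,dv .$$
By Fubini's theorem,
$$\int_{x+Q}\tilde g\,dm^u=\int_Qg(x+v)\,dv+O(R^{k-1}).$$
Apply (2) to $\tilde g$ and to $\tilde 1$, and eliminate $m^u(x+Q)$. This proves the lemma with $\bar g=m(\tilde g)/m(\tilde1)$. ∎

## 3 Reduction to towers of cocycles

In this section $f$ is an arbitrary Anosov diffeomorphism.

**Definition 3.1.** A *tower* for $f$ consists of the following data. First, $f$-invariant equivalence relations
$$\mathcal H_0\subset\mathcal H_1\subset\dots\subset\mathcal H_r,$$
where $\mathcal H_0$ is the diagonal and $\mathcal H_r$ is the set of all unstable pairs. Second, for $1\le j\le r$, a finite-dimensional normed space $E_j$, a map $A_j\in\mathrm{GL}(E_j)$ whose eigenvalues all have the same modulus $\mu_j>1$, and a map $\pi_j:\mathcal H_j\to E_j$. These must satisfy:

- **(T1)** $\pi_j(x,z)=\pi_j(x,y)+\pi_j(y,z)$, $\;\pi_j(fx,fy)=A_j\pi_j(x,y)$, and $\pi_j^{-1}(0)=\mathcal H_{j-1}$.
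- **(T2)** $\pi_j$ is Hölder continuous, hence bounded, on every $\mathcal H_j\cap\mathcal U_R$.
- **(T3)** For every $R$ there is $R'$ such that, for all $x\in M$ and $|w|\le R$, some pair $(x,y)\in\mathcal H_j\cap\mathcal U_{R'}$ has $\pi_j(x,y)=w$.
- **(T4)** There is $K$ with the following property. For all $R$ and all $\mu>\mu_j$ there is $C$ such that, if $(x,y)\in\mathcal H_j\cap\mathcal U_R$ and $n\ge0$, then $f^nx$ and $f^ny$ are joined by a chain of at most $C\mu^n$ steps, each lying in $\mathcal H_j\cap\mathcal U_K$.

The definition does not mention stable leaves, and the numbers $\mu_j$ need not be increasing.

**Theorem 3.2.** *An Anosov diffeomorphism that has a tower is algebraic.*

We fix a tower and verify the condition of Theorem 2.1.

### 3.1 Invariance under stable holonomy

**Lemma 3.3.** *For all $j\ge1$ and $R$ there is $\delta>0$ such that, if $(x,y)\in\mathcal H_j\cap\mathcal U_R$ and $d^s(x,x')\le\delta$, then*
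$$(x',h(y))\in\mathcal H_j\quad\text{and}\quad\pi_j(x',h(y))=\pi_j(x,y).$$

*Proof.* The first assertion is trivial for $j=r$. By (T1), the second assertion for $j$ implies the first for $j-1$. So we assume the first assertion for $j$ and all radii, and prove the second. We may take $R\ge K$.

Let $R_1\ge R$ be at least the bound in (H2) for paths of length $R$. Let $\theta$ be a Hölder exponent of $\pi_j$ on $\mathcal H_j\cap\mathcal U_{R_1}$, and choose $\mu_j<\mu<\mu_j\lambda^\theta$. Applying (T4) with a number between $\mu_j$ and $\mu$, we find $m\geq 1$ such that the $f^m$-image of any pair in $\mathcal H_j\cap\mathcal U_R$ is joined by a chain of at most $\mu^m$ steps in $\mathcal H_j\cap\mathcal U_R$.

Start with $(x,y)$, apply $f^m$, replace each step by such a chain, and repeat. For every multiple $n$ of $m$ this produces points $x=z_0,z_1,\dots,z_N=y$ with
$$N\le\mu^n,\qquad(f^nz_l,f^nz_{l+1})\in\mathcal H_j\cap\mathcal U_R .$$
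A point introduced at time $im$ lies, at time zero, within $R\mu^m\lambda^{-im}$ of an earlier point. These distances are summable. So all the $z_l$ lie in $B^u(x,R')$, where $R'$ does not depend on $n$.

Choose $\delta\le\delta_{R'+R}$ so small that the first assertion holds for the radius $R'$. Then all the points $h(z_l)$ are $\mathcal H_j$-equivalent to $x'$.

Let $c$ be a minimizing leaf geodesic from $f^nz_l$ to $f^nz_{l+1}$. Its preimage under $f^n$ lies in $B^u(x,R'+R)$, and the path $f^nhf^{-n}c$ stays within $\varepsilon_0\lambda^{-n}$ of $c$. By (H2), the pair $(f^nh(z_l),f^nh(z_{l+1}))$ lies in $\mathcal H_j\cap\mathcal U_{R_1}$. By (T2), its $\pi_j$-value differs from that of $(f^nz_l,f^nz_{l+1})$ by at most $C\lambda^{-\theta n}$. Summing over $l$ and using (T1),
$$|\pi_j(x',h(y))-\pi_j(x,y)|\le C\,\|A_j^{-n}\|\,\mu^n\lambda^{-\theta n}.$$
The right side tends to zero, since $\|A_j^{-n}\|^{1/n}\to\mu_j^{-1}$. ∎

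### 3.2 Global product structure

Let $\sigma:[0,1]\to W^s(x)$ be a path starting at $x$, and let $y\in W^u(x)$. A *transport of $y$ along $\sigma$* is a path $\tau$ in $W^s(y)$, starting at $y$, such that the pairs $(\sigma(t),\tau(t))$ are unstable pairs of bounded size. Being a transport of one another is an equivalence relation on stable paths.

For $t$ near $t_0$, a transport satisfies
$$\tau(t)=h_{\sigma(t_0),\sigma(t)}(\tau(t_0)).$$
Indeed, the two sides are close in a stable leaf, and by (H1) they are close in an unstable leaf. Hence a transport is unique if it exists. By Lemma 3.3, it preserves membership of $\mathcal H_j$ and the value of $\pi_j$.

**Lemma 3.4.** *Every $y\in W^u(x)$ can be transported along every stable path starting at $x$.*

*Proof.* We prove this for $(x,y)\in\mathcal H_j$ by induction on $j$. The case $j=0$ is trivial.

Put $w=\pi_j(x,y)$, and let $R'$ be given by (T3) for the radius $|w|$. Cut $\sigma$ at times $0=t_0<\dots<t_p=1$ into pieces of $d^s$-diameter at most $\delta_{R'}$. Suppose the transport $\tau$ exists up to time $t_i$. Then $\pi_j(\sigma(t_i),\tau(t_i))=w$.

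Choose $z\in B^u(\sigma(t_i),R')$ with $\pi_j(\sigma(t_i),z)=w$. By (H3), the point $z$ has a transport $\zeta$ along the next piece of $\sigma$. By (T1), $(z,\tau(t_i))\in\mathcal H_{j-1}$. So $\tau(t_i)$ has a transport along $\zeta$ by induction, and this extends $\tau$ up to time $t_{i+1}$. ∎

**Lemma 3.5.** *In $\widetilde M$, a stable leaf and an unstable leaf meet at most once.*

*Proof.* Let $\tau$ be a transport along $\sigma$. If $\sigma_1$ is uniformly close to $\sigma$ in the stable leaf and has the same endpoints, then $t\mapsto h_{\sigma(t),\sigma_1(t)}(\tau(t))$ is a transport along $\sigma_1$ with the same endpoints as $\tau$. Stable leaves are simply connected, so transport defines bijections
$$H_{x,x'}:W^u(x)\to W^u(x'),\qquad x'\in W^s(x),$$
that depend only on $x$ and $x'$. They satisfy $H_{x',x''}H_{x,x'}=H_{x,x''}$. They also satisfy $H_{y,y'}=H_{x,x'}$ whenever $y'=H_{x,x'}(y)$.

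For $a,b$ in a product box $B\subset\widetilde M$, let $a'$ be the intersection of the stable plaque of $a$ with the unstable plaque of $b$. Put
$$H^B_{a,b}=H_{a,a'}:W^u(a)\to W^u(b).$$
The two identities give $H^B_{b,c}H^B_{a,b}=H^B_{a,c}$, and these maps are compatible with passing to smaller boxes. The sets $W^u(a)$ therefore form a local system on $\widetilde M$.

As $\widetilde M$ is simply connected, there are bijections $p_a:W^u(a)\to X$ onto a fixed set such that $p_bH^B_{a,b}=p_a$. If $a,b$ lie in one unstable plaque, then $H^B_{a,b}$ is the identity, so $p_a$ depends only on the leaf $W^u(a)$. If they lie in one stable plaque, then $H^B_{a,b}(a)=b$. Hence $a\mapsto p_a(a)$ is injective on unstable leaves and constant on stable leaves. ∎

### 3.3 Polynomial bounds

A *$(j,D)$-chain* is a sequence $x_0,\dots,x_L$ in $\widetilde M$, with $L\ge1$, in which each step either has $d^s$-length at most $D$ or belongs to $\mathcal H_j\cap\mathcal U_D$.

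**Lemma 3.6.** *For all $j$ and $D$ there are constants $C,b$ such that every $(j,D)$-chain admits a point $z\in W^s(x_0)\cap W^u(x_L)$ with*
$$d^s(x_0,z)+d^u(z,x_L)\le CL^b .$$

*Proof.* For $j=0$ take $z=x_L$. Let $j\ge1$, and assume the lemma for $j-1$ and all $D$.

Let $w_i$ be the sum of $\pi_j(x_l,x_{l+1})$ over the unstable steps with $l<i$. By (T2), $|w_i|\le CL$. So there is $n\le C\log(2L)$ with $|A_j^{-n}w_i|\le1$ for all $i$. Let $R'$ be given by (T3) for the radius $1$, and let $\delta\le\delta_{R'}$ be given by Lemma 3.3 for the radius $R'$.

Let $F$ be a lift of $f$. Apply $F^{-n}$ to the chain and cut the stable steps into steps of length at most $\delta$. This gives a chain $x'_0,\dots,x'_{L'}$ with $L'\le C\kappa^nL$. Its unstable steps still have size at most $D$, and its partial sums $w'_i$ satisfy $|w'_i|\le1$. Choose $y_i\in B^u(x'_i,R')$ with $\pi_j(y_i,x'_i)=w'_i$, taking $y_0=x'_0$.

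If the step from $x'_i$ to $x'_{i+1}$ is unstable, then $\pi_j(y_i,y_{i+1})=0$. So $(y_i,y_{i+1})$ is an $\mathcal H_{j-1}$-pair of size at most $2R'+D$.

If the step is stable, put $y_i^+=h_{x'_i,x'_{i+1}}(y_i)$. Then $d^s(y_i,y_i^+)\le\varepsilon_0$, and Lemma 3.3 gives $\pi_j(y_i^+,x'_{i+1})=w'_i=w'_{i+1}$. So $(y_i^+,y_{i+1})$ is an $\mathcal H_{j-1}$-pair, and its size is bounded by (H2).

Thus $x'_0$ is joined to $y_{L'}$ by a $(j-1,D')$-chain with at most $2L'$ steps, where $D'$ depends only on $j$ and $D$. By induction there is $z'\in W^s(x'_0)\cap W^u(x'_{L'})$ such that $d^s(x'_0,z')+d^u(z',x'_{L'})$ is bounded by a polynomial in $L'$. Take $z=F^n(z')$. Both $L'$ and $\kappa^n$ are bounded by polynomials in $L$, which proves the lemma. ∎

*Proof of Theorem 3.2.* By the local product structure, any $x,y\in\widetilde M$ are joined by an $(r,1)$-chain with at most $C(1+d(x,y))$ steps. Lemma 3.6 gives a point of $W^s(x)\cap W^u(y)$ with polynomial bounds, and Lemma 3.5 shows that it is unique. Theorem 2.1 now applies. ∎

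## 4 Proof of Theorem A

In this section $f$ is transitive and $M$ carries an unstable action of $\mathbb R^k$, written additively as in Section 2.3. We first show that $f$ is asymptotically linear along the leaves, and then build a tower from its linear part.

**Lemma 4.1.** *There are $A\in\mathrm{GL}(k,\mathbb R)$, with all eigenvalues of modulus greater than one, and $0<\varepsilon<1$ such that*
$$|f(x+v)-f(x)-Av|\le C(1+|v|)^{1-\varepsilon}\qquad\text{for all }x\in M,\ v\in\mathbb R^k .$$

*Proof.* Put $\zeta(x,v)=f(x+v)-f(x)$. Then $\zeta(x,v+w)=\zeta(x,v)+\zeta(x+v,w)$. By Lemma 2.2, $|\zeta(x,v)|\le C(1+|v|)$, and the maps $g_i(x)=\zeta(x,b_i)$ are Hölder, where $b_1,\dots,b_k$ is the standard basis. Define $A$ by $Ab_i=\bar g_i$, applying Lemma 2.4 to each coordinate.

Let $n\ge1$ and $w\in[0,\sqrt n]^k$. The cocycle identity gives
$$\zeta(x,nb_i)=\zeta(x+w,nb_i)+O(\sqrt n)=\sum_{l<n}g_i(x+lb_i+w)+O(\sqrt n).$$
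Averaging over $w$ and using Lemma 2.4, we obtain $\zeta(x,nb_i)=nAb_i+O(n^{1-\varepsilon})$ for some $\varepsilon>0$. The cocycle identity extends this to negative $n$, and then to all $v$.

For fixed $n$ it follows that
$$f^n(x+v)-f^n(x)=A^nv+o(|v|)\qquad\text{as }|v|\to\infty.\tag{3}$$
Since $f^n$ expands $d^u$ by at least $\lambda^n$, Lemma 2.2 and (3) give $|A^nv|\ge c\lambda^n|v|$, with $c>0$ independent of $n$. So every eigenvalue of $A$ has modulus at least $\lambda$. ∎

Let $1<\mu_1<\dots<\mu_r$ be the moduli of the eigenvalues of $A$, and put $\mu_0=1$. Let $\mathbb R^k=E_1\oplus\dots\oplus E_r$ be the corresponding $A$-invariant splitting, and $A_j=A|_{E_j}$. We write $v^{j}$, $v^{<j}$ and $v^{\ge j}$ for the components of $v$ in $E_j$, $E_{<j}=\bigoplus_{i<j}E_i$ and $E_{\geq j}=\bigoplus_{i\geq j}E_i$.

For an unstable pair $(x,y)$ put $v_n=f^ny-f^nx$. By Lemma 4.1,
$$v_{n+1}=Av_n+e_n,\qquad|e_n|\le C(1+|v_n|)^{1-\varepsilon}.\tag{4}$$
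Define
$$\mathcal H_j=\Big\{(x,y):\limsup_{n\to\infty}|v_n|^{1/n}\le\mu_j\Big\}.$$
These are $f$-invariant equivalence relations. By (4), $\mathcal H_r$ contains all unstable pairs. Since $f$ expands $d^u$, the relation $\mathcal H_0$ is the diagonal.

Call $\mu$ *admissible* for $j$ if $\mu^{1-\varepsilon}<\mu_j<\mu$. For a pair in $\mathcal H_j$ and admissible $\mu$ we have $|e_n|=O(\mu^{(1-\varepsilon)n})$, with a constant depending on the pair. So the limit
$$\pi_j(x,y)=\lim_{n\to\infty}A_j^{-n}v_n^{j}=v_0^j+\sum_{n\ge0}A_j^{-n-1}e_n^j$$
exists. The next lemma makes the estimates uniform.

**Lemma 4.2.** *Let $\mu$ be admissible for $j$, let $a\in E_{<j}$ and $w\in E_j$, and put $\beta=1+|a|+|w|$. Let $(x,y)$ be an unstable pair with $v_0^{<j}=a$. Suppose that either*

1. *$N$ is finite and $v_N^{\ge j}=A^Nw$, or*
2. *$N=\infty$, $(x,y)\in\mathcal H_j$ and $\pi_j(x,y)=w$.*

*Then, for all integers $0\le n\le N$ and with $C$ depending only on $\mu$,*
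$$|v_n|\le C\beta\mu^n,\qquad|v_n^{\ge j}-A^nw|\le C(\beta\mu^n)^{1-\varepsilon}.$$

*Proof.* In both cases (4) gives
$$v_n^{<j}=A^na+\sum_{l<n}A^{n-1-l}e_l^{<j},\qquad v_n^{\ge j}=A^nw-\sum_{n\le l<N}A^{n-1-l}e_l^{\ge j}.$$
In case (2), the second formula holds because $A^{-l}v_l^{\ge j}\to w$ as $l\to\infty$.

The number $S=\sup_{n\le N}\mu^{-n}(1+|v_n|)$ is finite, and $|e_l|\le C(S\mu^l)^{1-\varepsilon}$. Choose $\nu$ with $\mu^{1-\varepsilon}<\nu<\mu_j$. For $m\ge0$,
$$\|A^m|_{E_{<j}}\|\le C\mu_j^m,\qquad\|A^{-m}|_{E_{\ge j}}\|\le C\nu^{-m}.$$
The first sum above is therefore at most $CS^{1-\varepsilon}\mu_j^n$, and the second is at most $C(S\mu^n)^{1-\varepsilon}$. Hence $S\le C(\beta+S^{1-\varepsilon})$, which forces $S\le C\beta$. Both estimates follow. ∎

For $(x,y)\in\mathcal H_j$ put
$$\Pi_j(x,y)=\big((y-x)^{<j},\,\pi_j(x,y)\big)\in E_{<j}\oplus E_j .$$
This map is additive. Lemma 4.2 with $n=0$ gives $|v_0|\le C\beta$, and also $\beta\le C(1+|v_0|+\beta^{1-\varepsilon})$. Hence
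$$|y-x|\le C(1+|\Pi_j(x,y)|),\qquad|\Pi_j(x,y)|\le C(1+|y-x|).\tag{5}$$

**Lemma 4.3.** *For all $x\in M$ and $(a,w)\in E_{<j}\oplus E_j$ there is $y$ with $(x,y)\in\mathcal H_j$ and $\Pi_j(x,y)=(a,w)$.*

*Proof.* Fix $N$ and consider the continuous self-map of $E_{\ge j}$ given by
$$t\mapsto A^{-N}\big(f^N(x+a+t)-f^N(x)\big)^{\ge j}.$$
By (3) it equals $t+o(|t|)$ as $|t|\to\infty$, so it is surjective by Brouwer's fixed point theorem. Let $t_N$ be a preimage of $w$.

The pair $(x,x+a+t_N)$ falls under case (1) of Lemma 4.2. So the $t_N$ are bounded, and a subsequence converges to some $t$. By continuity, the pair $(x,x+a+t)$ satisfies both estimates of Lemma 4.2 for all $n$ and all admissible $\mu$. The first estimate shows that it lies in $\mathcal H_j$. The second shows that its $\pi_j$-value is $w$. ∎

**Proposition 4.4.** *The relations $\mathcal H_j$ and the maps $\pi_j$ form a tower.*

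*Proof.* **(T1)** Additivity and equivariance are clear, and $\pi_j$ vanishes on $\mathcal H_{j-1}$.

Conversely, suppose $\pi_j(x,y)=0$. The second estimate of Lemma 4.2, applied at time zero to the pair $(f^nx,f^ny)$, gives
$$|v_n^{\ge j}|\le C(1+|v_n^{<j}|)^{1-\varepsilon}.$$
If $j=1$, then $v_n$ is bounded and $x=y$. If $j>1$, then (4) gives
$$v_{n+1}^{<j}=Av_n^{<j}+O\big((1+|v_n^{<j}|)^{1-\varepsilon}\big).$$
For every $\eta>0$ there is thus a norm on $E_{<j}$ in which $|v_{n+1}^{<j}|\le(\mu_{j-1}+\eta)|v_n^{<j}|+C_\eta$. Hence $(x,y)\in\mathcal H_{j-1}$.

**(T2)** By Lemma 4.2 and (5), there is $q<1$ such that
$$|\pi_j(x,y)-A_j^{-n}v_n^j|\le Cq^n\qquad\text{on }\mathcal H_j\cap\mathcal U_R.$$
Let $(x,x+v)$ and $(x',x'+v')$ be two such pairs at distance $\delta\le1$. For a suitable $\theta>0$ we have $|v-v'|\le C\delta^\theta$ by Lemma 2.2. For an integer $P\geq 1$ and $0\le l\le P$, the points $x_l=x+lv/P$ and $x'_l=x'+lv'/P$ then satisfy
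$$d(x_l,x'_l)\le C\delta^{\theta^2},\qquad d^u(x_l,x_{l+1})+d^u(x'_l,x'_{l+1})\le CP^{-\theta}.$$
Here we used the Hölder continuity of the action and (H1).

Take $P=\lceil\kappa^{n/\theta}\rceil$. The $f^n$-images of corresponding steps have bounded size and are $C\kappa^n\delta^{\theta^2}$-close. Applying Lemma 2.2 to each step and summing gives $|v_n-v'_n|\le C\Lambda^n\delta^{\theta'}$, for constants $\Lambda>1$ and $\theta'>0$. The two values of $\pi_j$ therefore differ by at most $C(q^n+\Lambda^n\delta^{\theta'})$. Choosing $n$ to be a small multiple of $\log(1/\delta)$ proves Hölder continuity.

**(T3)** This follows from Lemma 4.3 with $a=0$, together with (5).

**(T4)** We may assume that $\mu$ is admissible. For $(x,y)\in\mathcal H_j\cap\mathcal U_R$, Lemma 4.2 and (5) show that $\xi=\Pi_j(f^nx,f^ny)$ has norm at most $C\mu^n$. Put $P=\lfloor|\xi|\rfloor+1$. By Lemma 4.3 there are $\mathcal H_j$-equivalent points $z_0=f^nx,z_1,\dots,z_P=f^ny$ with $\Pi_j(z_0,z_l)=l\xi/P$. Each step has $|\Pi_j|\le1$. By (5), its size is bounded by a constant independent of $R$ and $\mu$. ∎

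*Proof of Theorem A.* Assume (1). After passing to the finite cover and lifting an iterate, we are in the setting of this section. Proposition 4.4 and Theorem 3.2 show that the lift is algebraic, and hence so is $f$.

On each unstable leaf, the conjugacy and its inverse are uniformly continuous for the leaf metrics, so they are quasi-isometries. By Lemma 2.2, the $k$-dimensional group $N^u$ is therefore quasi-isometric to $\mathbb R^k$. Its volume growth has degree $\sum_i i\dim(\gamma_i/\gamma_{i+1})$, where $(\gamma_i)$ is its lower central series [Gu]. This degree equals $k$ only if $N^u$ is abelian, which proves (2).

The implication from (2) to (1) is Lemma 2.3. ∎

## 5 Examples and applications

When the action is normalized by $f$, a tower can be read off from the group.

**Proposition 5.1.** *An Anosov diffeomorphism that normalizes an unstable action has a tower.*

*Proof.* We have $\chi(fx,fy)=\alpha(\chi(x,y))$. Backward iteration and Lemma 2.2 show that $\alpha^{-n}(g)\to e$ for all $g\in G$. So all eigenvalues of $d\alpha$ have modulus greater than one.

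Let $H\le G$ be a nontrivial closed connected $\alpha$-invariant subgroup. Let $\mu(H)$ be the spectral radius of $\alpha$ on the vector space $H/[H,H]$. Let $E(H)$ be the quotient of this space by the generalized eigenspaces for eigenvalues of smaller modulus. The kernel of $H\to E(H)$ is again closed, connected and $\alpha$-invariant, and it has smaller dimension. Starting from $G$, we obtain a series
$$G=G_r\supset G_{r-1}\supset\dots\supset G_0=\{e\}$$
with surjective homomorphisms $p_j:G_j\to E_j=E(G_j)$ whose kernels are the $G_{j-1}$. Put
$$\mathcal H_j=\chi^{-1}(G_j),\qquad\pi_j=p_j\circ\chi,\qquad\mu_j=\mu(G_j),$$
and let $A_j$ be induced by $\alpha$. Property (T1) holds by construction, and (T2) and (T3) follow from Lemma 2.2.

For (T4), let $(\gamma_i)$ be the lower central series of the Lie algebra of $G_j$, and write $\gamma_i=V_i\oplus\gamma_{i+1}$. By [Gu], the word length of $\exp(\sum Y_i)$, where $Y_i\in V_i$, with respect to a fixed compact neighbourhood of $e$ in $G_j$ is at most
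$$C\Big(1+\sum_i\|Y_i\|^{1/i}\Big).$$
The spectral radius of $d\alpha$ on $\gamma_1/\gamma_{i+1}$ is at most $\mu_j^i$. So, for $\mu>\mu_j$ and $Y$ in a bounded set, the $V_i$-component of $d\alpha^n(Y)$ has norm at most $C\mu^{in}$. Hence $\alpha^n(\exp Y)$ is a product of at most $C\mu^n$ elements of that neighbourhood. Letting the partial products act on $f^nx$ gives the required chain. ∎

*Proof of Theorem B.* One direction is Lemma 2.3. The other follows from Proposition 5.1, Theorem 3.2 and the remark after Theorem 2.1. ∎

*Proof of Corollary C.* A two-dimensional nilpotent Lie algebra is abelian, so this is the case $k=2$ of Theorem A. ∎

*Proof of Corollary D.* In case (1), the flows of the $X_i$ define a smooth action of $\mathbb R^k$ whose orbits are the unstable leaves. It is free because the leaves are simply connected, so Theorem A applies.

In case (2), put $X_v=\sum v_iX_i$ for $v\in\mathbb R^k$. Then $f_*X_v=X_{Av}$ for an expanding matrix $A$. Since $E^u$ is integrable, we can define a continuous map $c:M\to\mathrm{Hom}(\Lambda^2\mathbb R^k,\mathbb R^k)$ by
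$$[X_v,X_w](x)=X_{c_x(v,w)}(x).$$
It satisfies $c_{fx}=A\cdot c_x$ for the natural action of $A$. As $c$ is bounded, it takes values in the subspace of vectors with bounded $A^{\mathbb Z}$-orbit, and $A$ preserves a norm on that subspace. Hence $\|c_x-c_y\|=\|c_{f^nx}-c_{f^ny}\|$ for all $n\in\mathbb Z$. It follows that $c$ is constant on stable and on unstable leaves, and therefore on $M$.

So the $X_i$ span a Lie algebra. It is nilpotent because $A$ is an expanding automorphism of it. The corresponding simply connected group acts smoothly on $M$, and its orbits are the unstable leaves. As before the action is free, and it is normalized by $f$. Theorem B applies. ∎

We end with an example showing that Theorem A reaches beyond tori, and why the proof needs a tower rather than the action itself.

**Example 5.2.** Deré [Der] constructed Anosov automorphisms of six-dimensional two-step nilmanifolds with $\dim E^u=2$. Their unstable subgroup is $\mathbb R^2$, so they satisfy the conditions of Theorem A, although the manifolds are not finitely covered by tori.

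The automorphism has determinant $\pm1$ on both the abelianization and the commutator subalgebra, so each of these carries one expanding eigenvalue. Thus $E^u$ is spanned by eigenvectors $Y$ and $Z$, where $Z=[X,Y]$ for some stable vector $X$. Since
$$\exp(tX)\exp(yY+zZ)=\exp\big(yY+(z+ty)Z\big)\exp(tX),$$
stable holonomy in the direction $X$ is a shear, and it does not preserve the action of $\mathbb R^2$. It preserves the increments of $y$, and it preserves the increments of $z$ on the level sets of $y$. These are the two cocycles $\pi_2$ and $\pi_1$ constructed in Section 4.
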